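\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\newcommand{\one}{\mathbf{1}}
\newcommand{\zero}{\mathbf{0}}
\newcommand{\real}{\mathbb{R}}
\newcommand{\tQ}{\widetilde{Q}}

\begin{document}

\title{Strongly Polynomial Algorithms for\\
Multi-Type Branching Processes\\
and Probabilistic Polynomial Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the least fixed point of a probabilistic polynomial system can be
approximated in strongly polynomial time. The number of arithmetic operations and
comparisons needed for additive error $\epsilon$ is polynomial in the number of
variables and terms and in $\log(1/\epsilon)$, whatever the coefficients and
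exponents are, and all intermediate numbers have polynomial length. For systems in
simple normal form with $n$ variables the count is $n^{O(1)}\log\log(1/\epsilon)$,
and this dependence on $\epsilon$ is optimal.

A second algorithm for such systems uses
$O(n^\omega(\log^5|P|+\log\log(1/\epsilon)))$ unit-cost operations, where $|P|$ is the
encoding size and $n^\omega$ is the cost of matrix multiplication. Both results
improve the bounds of Etessami, Stewart and Yannakakis, in which the number of Newton
iterations grows linearly with $|P|$. They apply to extinction probabilities of
multi-type branching processes and termination probabilities of stochastic
context-free grammars.
\end{abstract}

\section{Introduction}

In a {\em multi-type branching process}, each individual is replaced, independently
of the others, by a random set of offspring whose distribution depends on its type.
A basic question is how likely it is that the descendants of one individual die out.
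The same question, asked about derivations, defines the {\em termination
probabilities} of a {\em stochastic context-free grammar}.

Both lead to a system of equations $x_i=P_i(x)$, $i=1,\ldots,n$, in which each $P_i$
is a polynomial whose coefficients are nonnegative and have sum at most $1$. This is
called a {\em probabilistic polynomial system} (PPS). The desired probabilities form
its {\em least fixed point} (LFP) $q^*\in[0,1]^n$; see \cite{Harris,EY}. They can be
irrational, so the task is to compute $q^*$ within a given additive error $2^{-j}$.
We write $|P|$ for the encoding size of a PPS with rational coefficients.

When the system is linear, $q^*$ is a vector of hitting probabilities in a Markov
chain. It is then found by one Gaussian elimination, with a number of operations that
does not depend on the transition probabilities. We ask how much of this remains true
for nonlinear systems.

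\medskip
{\bf Previous Work.}
Etessami and Yannakakis \cite{EY} showed that a decomposed form of Newton's method
converges to $q^*$, and that the coordinates of $q^*$ equal to $0$ or $1$ can be found
in polynomial time. Esparza, Kiefer and Luttenberger \cite{EKL} analyzed the rate of
convergence. Esparza, Gaiser and Kiefer \cite{EGK} gave a {\em strongly} polynomial
algorithm for the qualitative question of whether $q^*=\one$. Meini and Poloni
\cite{MP} rewrote quadratic systems in terms of the survival probabilities $\one-q^*$,
and obtained an iteration with fast local convergence near criticality.

The approximation problem was placed in polynomial time by Etessami, Stewart and
Yannakakis \cite{ESY}. They bring the system to a quadratic {\em simple normal form}
(SNF), remove the coordinates equal to $0$ or $1$, and prove that $4|P|+j+2$ rounded
Newton iterations give error $2^{-j}$. With exact arithmetic, $O(|P|+\log j)$
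iterations suffice \cite[Appendix C]{ESY}. This amounts to
\[ O\big(n^\omega(|P|+\log j)\big) \]
arithmetic operations, which is the best published bound that we know of. For
monotone systems whose coefficients need not sum to at most $1$, see \cite{SEY}.

The term $|P|$ cannot be removed by a better analysis. Already with four variables,
Newton's method can need $\Omega(|P|)$ iterations to reach error $1/4$
(Proposition~\ref{prop:limits}). In that example the answer depends on the ratio of
two arbitrarily small quantities, so rounding the input does not help either.

\medskip
{\bf Our Results.}
We prove that $q^*$ can be approximated in strongly polynomial time, for every PPS
(Corollary~\ref{cor:general}). The only operations are $+,-,\times,/$ and comparison.
Their number depends neither on the coefficients nor on the exponents, which may be
written in binary. For a system in SNF, $O(n^5+n^3\log j)$ operations suffice for
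arbitrary real coefficients (Theorem~\ref{thm:real}), and $n^{O(1)}\log j$ suffice if
we also require numbers of polynomial length (Theorem~\ref{thm:turing}). The algorithm
has three parts.

1. We estimate the survival probabilities within a factor that depends only on $n$.
Each variable is treated as being of order $1$, or as the square root of its input, or
as linear in its input. Linear variables are eliminated exactly. A variable changes
its class at most twice, so this takes at most $2n$ moves.

2. The final classification gives a change of coordinates in which the system is well
conditioned. In those coordinates we run Newton's method.

3. The estimates in the first part are radicals. We show that they can either be
replaced cheaply by powers of $2$, or else the input is so long that we can afford to
handle them exactly.

Our second result is an algorithm that uses
\[ O\big(n^\omega(\log^5|P|+\log j)\big) \]
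unit-cost operations (Theorem~\ref{thm:fast}). Up to logarithmic factors, this is the
cost of one elimination in the linear case. The algorithm maintains an estimate of the
survival probabilities within a factor $K$. Where a Newton step replaces $K$ by about
$K/2$, one of our rounds replaces it by $K^{3/4}$.

Section 2 fixes notation and recalls the results we use. Section 3 proves the bound
for real coefficients, and Section 4 treats the Turing model. Section 5 gives the
second algorithm. Section 6 discusses what cannot be improved and what remains open.
Some routine proofs are in the Appendix.

\section{Definitions and Background}

An {\em operation} is an addition, subtraction, multiplication, division or comparison
of two numbers. The only constants are $0$ and $1$, and there is no rounding or root
operation. An approximation algorithm is {\em strongly polynomial} if its number of
operations is polynomial in $j$ and in the number of input numbers, and if, on
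rational input, all numbers that occur have length polynomial in $|P|$ and $j$
(cf.\ \cite{GLS,LSW}). As in \cite{ESY}, $|P|$ is the number of variables plus the
number of bits in all nonzero coefficients and exponents.

We fix $\omega\in(2,3)$ such that $n\times n$ matrices can be multiplied with
$O(n^\omega)$ operations. Inversion and triangular factorization then have the same
cost \cite{BH}. Logarithms are in base $2$, and in complexity bounds we assume
$n,j\geq2$. Products, quotients, minima and inequalities of vectors are
coordinatewise. The unit vectors are $e_k$, and $\|\cdot\|$ is the maximum norm or its
induced matrix norm. We call $u$ a {\bf\em $K$-estimate} of $y$ if $y\leq u\leq Ky$.

A PPS is in SNF if each $P_i$ is either affine or a monomial $x_kx_l$, possibly with
$k=l$. Auxiliary variables and repeated squaring bring any PPS to this form, with size
$O(|P|)$ \cite[Proposition 2.1]{ESY}. The number of new variables depends on the
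lengths of the exponents. We remove that dependence in Corollary~\ref{cor:general}.

\begin{prop}[\cite{EY,EGK,ESY}]\label{prop:known}
Let $x=P(x)$ be a PPS in SNF, with Jacobian $P'$.
\begin{enumerate}
\item[(a)] The coordinates with $q^*_i\in\{0,1\}$ can be found with $O(n^\omega)$
operations, and also in strongly polynomial time with $O(n^3)$ operations.
\item[(b)] If $\zero<q^*<\one$, then $P'(x)$ has spectral radius less than $1$ for
all $\zero\leq x\leq q^*$.
\item[(c)] If moreover the coefficients are rational, then $1-q^*_i\geq2^{-4|P|}$ for
all $i$.
\end{enumerate}
\end{prop}

The algorithm for (a) consists of graph searches and at most two linear systems for
each strongly connected component \cite[Section 3]{EGK}, which gives both counts.
Parts (b) and (c) are Theorems 3.6 and 3.12 of \cite{ESY}. Parts (a) and (b) hold for
real coefficients. Substituting the values $0$ and $1$ increases $|P|$ by at most a
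constant factor. {\bf\em Unless stated otherwise, we therefore assume that the PPS is
in SNF and that $\zero<q^*<\one$.}

As in \cite{MP}, we work with $y^*=\one-q^*$. It is a fixed point of
\[ F(y):=\one-P(\one-y)=b+Ay-Q(y,y). \]
Here $b=\one-P(\one)\geq\zero$ and $A=P'(\one)\geq0$. The symmetric bilinear map $Q$
has $Q_i(y,z)=(y_kz_l+y_lz_k)/2$ if $P_i=x_kx_l$, and $Q_i=0$ if $P_i$ is affine. The
Jacobian is $F'(y)=A-2Q(y,\cdot)$.

The map $F$ is monotone on $[0,1]^n$, maps this cube to itself, and satisfies
$F(\theta y)\geq\theta F(y)$ there for $\theta\in[0,1]$. By Tarski's theorem, every
$z\in[0,1]^n$ with $z\leq F(z)$ satisfies $z\leq y^*$. For $y^*\leq y\leq\one$,
Proposition~\ref{prop:known}(b) shows that
\[ X(y):=(I-F'(y))^{-1}=\textstyle\sum_{k\geq0}F'(y)^k \]
exists, and that $0\leq X(y)\leq X(y^*)$. From $y^*=F(y^*)$ we get
\begin{equation}\label{eq:cone}
(I-F'(y))\,y^*=b+Q(y^*,y^*)+2Q(y-y^*,y^*).
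\end{equation}

Let $\mathcal N(y)=\min\{\one,\ y+X(y)(F(y)-y)\}$ be the Newton step. It was shown in
\cite{ESY}, building on \cite{EKL}, that this step halves the error relative to $y^*$.
We use a slightly sharper form, proved in the Appendix.

\begin{lem}\label{lem:newton}
If $y\leq\one$ is a $(1+\lambda)$-estimate of $y^*$, then $\mathcal N(y)$ is a
$\big(1+\frac{\lambda^2}{1+2\lambda}\big)$-estimate. Hence $\lceil\log(K(j+1))\rceil$
steps turn a $K$-estimate $y\leq\one$ into a $(1+2^{-j})$-estimate.
\end{lem}

\section{Upper bounds that do not depend on the coefficients}\label{sec:real}

A {\em radical of index $\nu$} is a number $w^{1/\nu}$, stored as the pair $(w,\nu)$.
Multiplying, dividing or comparing two radicals of index $2^{O(n)}$ takes $O(n)$
operations, by repeated squaring.

\begin{thm}[{\bf Main Theorem of Section \ref{sec:real}}]\label{thm:real}
Given a PPS in SNF with $n$ variables and arbitrary real coefficients, we can compute
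$q^*$ within additive error $2^{-j}$ using $O(n^5+n^3\log j)$ operations. Within the
same bound we can compute radicals of index at most $4^{n+1}$ that approximate the
numbers $1-q^*_i$ with relative error $2^{-j}$.
\end{thm}

\subsection{Eliminating variables}

We add a coordinate $0$, with $y^*_0=1$, and write
$F(y)=\sum_{k=0}^nA_ky_k-Q(y,y)$. Here $A_0=b$, and $A_1,\ldots,A_n$ are the columns of
$A$. Coordinate $0$ is ignored whenever a vector is compared with, or subtracted from,
a vector in $\real^n$. The extended map $F:[0,1]^{n+1}\to[0,1]^n$ is still monotone and
still satisfies $F(\theta y)\geq\theta F(y)$.

Let $E\subseteq\{1,\ldots,n\}$ be a set of {\em eliminated} variables, let $\Pi$ be
the coordinate projection on $E$, and let $S=\{0,\ldots,n\}\setminus E$. We will only
use sets $E$ for which
\[ T:=(I-A\Pi)^{-1} \]
exists and is nonnegative. Let $M$ and $H$ be the matrices with columns
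\[ M_k=TA_k,\qquad H_k=e_k+\Pi M_k\qquad(k\in S). \]
Thus $Hs$ extends $s\in\real^S$ to all coordinates by solving the linear part of the
equations in $E$. Since $F(z)-z=\sum_{k\in S}A_kz_k-T^{-1}z-Q(z,z)$, we have
\begin{equation}\label{eq:elim}
T(F(z)-z)=Mz_S-z-TQ(z,z).
\end{equation}
In particular $y^*\leq Hy^*_S$.

For $h\in S\setminus\{0\}$, put $\bar M_{hk}=M_{hk}$ if $k\neq h$, and
$\bar M_{hh}=\max\{M_{hh}-1,0\}$. Define
\[ c_h=(TQ(H_h,H_h))_h,\qquad d_h=\max\{1-M_{hh},0\},\qquad
m_h(s)=\max_{k\in S}\bar M_{hk}s_k. \]
The matrix $T$ fixes every vector that vanishes on $E$. So if $F(z)_E=z_E$ and
$s=z_S$, then (\ref{eq:elim}) gives
\begin{equation}\label{eq:row}
(F(z)-z)_h=(\bar Ms)_h-d_hs_h-(TQ(z,z))_h.
\end{equation}
One may think of $m_h(s)$ as the largest input to variable $h$, and of $d_hs_h$ and
$c_hs_h^2$ as its linear and quadratic losses.

No row of $\bar M$ is zero. Otherwise (\ref{eq:row}) at $z=y^*>\zero$ would force
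$d_h=0$ and $(TQ)_h\equiv0$. Row $h$ of (\ref{eq:elim}) would then vanish identically,
although $T(F'(y^*)-I)$ is nonsingular.

For $s\in[0,1]^S$, let $z(s)$ be the greatest $z\in[0,1]^{n+1}$ with $z_S=s$ and
$z_E\leq F(z)_E$. By Tarski's theorem it exists and satisfies $z_E=F(z)_E$.

\begin{lem}\label{lem:extend}
If $TQ(Hs,Hs)\leq\frac12Ms$, then $\frac12Hs\leq z(s)\leq Hs$.
\end{lem}
\begin{proof}
Let $z=z(s)$. On $E$ we have $Hs=Ms$, and (\ref{eq:elim}) reads $z=Ms-TQ(z,z)$. This
gives $z\leq Hs$, and then $z\geq Ms-TQ(Hs,Hs)\geq\frac12Hs$ on $E$.
\end{proof}

\subsection{Estimating the survival probabilities}

We maintain a partition $S=C\cup R$, with $0\in C$ and with $c_h>0$ for all $h\in R$.
A positive vector $u_S$ is {\bf\em balanced} if
\[ u_h=1\quad(h\in C),\qquad
\tfrac18\,m_h(u)\leq c_hu_h^2\leq8\,m_h(u)\quad(h\in R). \]
We always extend it to all coordinates by $u=Hu_S$. The factor $8$ leaves room for the
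rounding in Section~\ref{sec:turing}.

After taking logarithms, the equations $c_hu_h^2=m_h(u)$ are those of a deterministic
Markov decision process with discount factor $1/2$. Such processes are known to be
solvable in strongly polynomial time; see \cite{MTZ}. The Appendix proves the
multiplicative version that we need.

\begin{lem}\label{lem:balanced}
There is a unique balanced vector with $c_hu_h^2=m_h(u)$ for all $h\in R$. Its
coordinates in $S$ are radicals of index at most $4^{n+1}$, and they can be computed
with $O(n^4)$ operations.
\end{lem}

\begin{defn}[The classification algorithm]
Start with $C=\{0,\ldots,n\}$ and $R=E=\emptyset$. Repeatedly compute a balanced
vector $u$, and apply the first of the following rules that is applicable.
\begin{enumerate}
\item[(R)] If some $h\in C\setminus\{0\}$ has $c_h>m_h(u)$, move one such $h$ to $R$.
\item[(E)] If some $h\in S\setminus\{0\}$ has $2d_hu_h>m_h(u)$, move one such $h$ to $E$.
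\end{enumerate}
Stop when neither rule applies.
\end{defn}

There are at most $2n$ moves. We mark the data after a move with primes. In a move (E)
we have $d:=d_h=1-M_{hh}>0$, and the Sherman--Morrison formula gives
\begin{equation}\label{eq:update}
T'=T+\frac{M_he_h^{\top}T}{d},\qquad
M'_k=M_k+\frac{M_{hk}}{d}M_h,\qquad
H'_k=H_k+\frac{M_{hk}}{d}H_h.
\end{equation}
So $T'$ exists and is nonnegative, and $c'_i\geq c_i$. Hence the algorithm is well
defined.

\begin{lem}\label{lem:compare}
Let $s,t\in\real^S$ be positive, with $s\leq t$ on $C$, and let
$\alpha_1,\alpha_2\geq1$. If $c_hs_h^2\leq\alpha_1m_h(s)$ and
$m_h(t)\leq\alpha_2c_ht_h^2$ for all $h\in R$, then $s\leq\alpha_1\alpha_2t$.
\end{lem}
\begin{proof}
Let $r=\max_hs_h/t_h$. If $r>1$, it is attained at some $h\in R$. Then
$r^2c_ht_h^2\leq\alpha_1m_h(s)\leq\alpha_1r\,m_h(t)\leq\alpha_1\alpha_2r\,c_ht_h^2$.
\end{proof}

The next lemma is the main step. Its middle inequality says that, at the scale $u$,
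each nonlinear term is at most a bounded multiple of the corresponding linear term.

\begin{lem}\label{lem:invariant}
There are explicit integers $\kappa=2^{O(n\log n)}$ and $K=2^{O(n^2\log n)}$,
depending only on $n$, such that every vector $u$ computed by the algorithm satisfies
\begin{equation}\label{eq:inv}
u\leq\kappa\one,\qquad TQ(u,H_k)\leq\kappa M_k\quad(k\in S),\qquad y^*\leq Ku.
\end{equation}
Moreover, whenever rule (R) does not apply,
\begin{equation}\label{eq:loss}
(TQ(u,u))_h\leq10n\kappa\,m_h(u)\qquad(h\in S\setminus\{0\}).
\end{equation}
\end{lem}

\begin{proof}
First we derive (\ref{eq:loss}) from (\ref{eq:inv}), for any $\kappa\geq1$. If (R)
does not apply, then $c_hu_h^2\leq8m_h(u)$ for all $h\in S\setminus\{0\}$. Write
$u=u_hH_h+r$, where $r=\sum_{k\neq h}u_kH_k$. Then
\[ (TQ(u,u))_h\leq c_hu_h^2+2(TQ(u,r))_h
\leq8m_h(u)+2\kappa\sum_{k\neq h}M_{hk}u_k\leq10n\kappa\,m_h(u). \]

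Initially $T=I$, $H_k=e_k$ and $u=\one$, so (\ref{eq:inv}) holds with $\kappa=K=1$. We
show that if it holds with $\kappa,K$ before a move, then it holds afterwards with
\[ \kappa'=10^4n^2\kappa,\qquad K'=10^4n^3\kappa K. \]
As there are at most $2n$ moves, this proves the lemma.

\smallskip
{\em Step 1: the old vector in the new system.} Let $w=H'u_{S'}$. We claim that
\begin{equation}\label{eq:step1}
w\leq2nu,\qquad T'Q(w,H'_k)\leq44n^2\kappa M'_k\ \ (k\in S'),\qquad
m'_i(u)\leq24c'_iu_i^2\ \ (i\in R').
\end{equation}
For a move (R) this is immediate: $T,M,H$ do not change, and the new element $h$ of
$R$ has $m_h(u)<c_h=c_hu_h^2$.

Consider a move (E). For $k\in S'$ we have $M_{hk}u_k\leq m_h(u)<2du_h$. Since
$|S'|\leq n$, formula (\ref{eq:update}) gives $w\leq2nu$. It also gives
\[ \bar M'_{ik}u_k\leq\bar M_{ik}u_k+M_{ih}M_{hk}u_k/d
\leq m_i(u)+2M_{ih}u_h\leq3m_i(u), \]
and the third part of (\ref{eq:step1}) follows because $m_i(u)\leq8c_iu_i^2$.

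For the second part, let $N$ be the matrix with columns $N_k=TQ(u,H_k)$, so that
$N\leq\kappa M$. By (\ref{eq:loss}),
$N_{hh}u_h\leq(TQ(u,u))_h\leq20n\kappa\,du_h$. Hence
\[ T'Q(u,H'_k)=N_k+\frac{M_{hk}}dN_h+\frac{N_{hk}}dM_h
+\frac{N_{hh}}d\cdot\frac{M_{hk}}dM_h\leq22n\kappa M'_k. \]
Together with $w\leq2nu$, this proves (\ref{eq:step1}).

\smallskip
{\em Step 2: the new vector.} Lemma~\ref{lem:compare}, with $\alpha_1=8$ and
$\alpha_2=24$, gives $u'\leq192u$ on $S'$. So $u'\leq192w$ in all coordinates. By
(\ref{eq:step1}), the first two parts of (\ref{eq:inv}) hold with $\kappa'$.

\smallskip
{\em Step 3: the upper bound on $y^*$.} Let $\theta=1/(88n^2\kappa K)$ and
$s=\theta y^*_{S'}$. Then $H's\leq\theta Kw$, so (\ref{eq:step1}) gives
$T'Q(H's,H's)\leq\frac12M's$. Let $z=z(s)$, taken with respect to $E'$. By
Lemma~\ref{lem:extend}, $z\geq\frac12H's$.

Since $F(\theta y^*)\geq\theta y^*$, the definition of $z(s)$ also gives
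$z\geq\theta y^*$. Thus $F(z)_i\geq F(\theta y^*)_i\geq s_i$ for $i\in R'$, and
(\ref{eq:row}) yields
\[ \tfrac14c'_is_i^2\leq(T'Q(z,z))_i\leq(\bar M's)_i\leq2n\,m'_i(s). \]
On $C'$ we have $s\leq\one=u'$. So Lemma~\ref{lem:compare} gives $s\leq64n\,u'_{S'}$.
Finally, $y^*\leq H'y^*_{S'}\leq(64n/\theta)u'\leq K'u'$.
\end{proof}

From now on, all data refer to the moment when the algorithm stops.

\begin{lem}\label{lem:stop}
We have $u\leq80n\kappa\,y^*$ and
$X(y^*)\sum_{h\in S\setminus\{0\}}m_h(u)e_h\leq160n\kappa\,y^*$.
\end{lem}
\begin{proof}
Let $\theta=1/(40n\kappa)$ and $z=z(\theta u_S)$. By (\ref{eq:inv}) and
Lemma~\ref{lem:extend}, $\theta u/2\leq z\leq\theta u$. Neither rule applies, so
(\ref{eq:row}) and (\ref{eq:loss}) give, for $h\in S\setminus\{0\}$,
\[ (F(z)-z)_h\geq\big(\theta-\tfrac\theta2-10n\kappa\theta^2\big)m_h(u)
=\tfrac\theta4\,m_h(u). \]
On $E$ we have $F(z)=z$. Now raise $z_0$ to $1$, which can only increase $F(z)$. Then
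$z\leq F(z)$ in the original system, so $z\leq y^*$. This proves the first claim.

Put $\Delta=y^*-z\geq\zero$. Expanding $F$ at $y^*$ gives
$F(z)-z=(I-F'(y^*))\Delta-Q(\Delta,\Delta)$. Hence
$X(y^*)(F(z)-z)\leq\Delta\leq y^*$, which proves the second claim.
\end{proof}

\subsection{From an estimate to high precision}

We now know $y^*$ within a factor $2^{O(n^2\log n)}$. The estimate consists of
radicals, which may be too small to evaluate with a bounded number of operations. So
we rescale the system before applying Newton's method.

Let $\hat u_i=\max_{k\in S}H_{ik}u_k$, so that $u/(n+1)\leq\hat u\leq u$. Let
$\sigma_i=\hat u_i$ for $i\in E$, and $\sigma_i=m_i(u)$ for $i\in S\setminus\{0\}$.
With coordinate $0$ again fixed at $1$, define
\[ \Phi(v)=\frac{T(F(\hat uv)-\hat uv)}{\sigma},\qquad v^*=\frac{y^*}{\hat u},\qquad
v^{(0)}=\min\Big\{\frac{\one}{\hat u},\ (n+1)K\one\Big\}. \]
Then $\Phi(v^*)=\zero$ and $\one/(80n\kappa)\leq v^*\leq v^{(0)}$.

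\begin{lem}\label{lem:cond}
There is an explicit integer $\Gamma=2^{O(n^2\log n)}$, with $\Gamma\geq(n+1)K$, such
that all coefficients of $\Phi$ have absolute value at most $\Gamma$, and
$\|\Phi'(v)^{-1}\|\leq\Gamma$ whenever $v^*\leq v\leq v^{(0)}$.
\end{lem}
\begin{proof}
We read off the coefficients from (\ref{eq:elim}). In a row $i\in E$, the constant and
linear coefficients are $M_{ik}u_k/\hat u_i$ and $-1$. In a row $h\notin E$ they are
$\bar M_{hk}u_k/m_h(u)$ and $-d_hu_h/m_h(u)$. All of these lie in $[-1,1]$. In each
row, the absolute values of the quadratic coefficients sum to at most
$(TQ(u,u))_i/\sigma_i\leq10n\kappa$, by (\ref{eq:inv}) and (\ref{eq:loss}).

Let $y=\hat uv$ and $X=X(y)$. The absolute row sums of $\Phi'(v)^{-1}$ form the vector
$|XT^{-1}|\sigma/\hat u$. For $h\notin E$, column $h$ of $XT^{-1}$ is $Xe_h$. For
$i\in E$, column $i$ is $X(I-A)e_i=e_i-2XQ(y,e_i)$. Therefore
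\[ |XT^{-1}|\sigma\ \leq\ X(y^*)\sum_{h\in S\setminus\{0\}}m_h(u)e_h
\ +\ \hat u\ +\ 2X(y^*)Q(y,\hat u). \]
Lemma~\ref{lem:stop} bounds the first term. For the last term, (\ref{eq:cone}) gives
$X(y^*)Q(y^*,y^*)\leq y^*$. The vectors $y$, $y^*$ and $\hat u$ agree within a factor
$2^{O(n^2\log n)}$, so the whole sum is at most $2^{O(n^2\log n)}\hat u$.
\end{proof}

The following standard fact is proved in the Appendix.

\begin{lem}\label{lem:root}
A radical of index $\nu\geq2$ and value at most $2^L$ can be approximated within
$2^{-L}$ using $O(\log\nu\cdot(\log\nu+\log L))$ operations.
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:real}]
Run the classification algorithm with the vectors of Lemma~\ref{lem:balanced}. Before
each move we compute $T,M,H$, find the balanced vector, and make $O(n^2)$ comparisons
of radicals. In total this takes $O(n^5)$ operations.

Newton's method is invariant under linear changes of the equations and of the
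variables. So Lemma~\ref{lem:newton} applies to the iteration
\[ v\ \mapsto\ \min\{v^{(0)},\ v-\Phi'(v)^{-1}\Phi(v)\}, \]
started at $v^{(0)}$. The iterates stay between $v^*$ and $v^{(0)}$, and they reach a
$(1+2^{-j-1})$-estimate of $v^*$ after $r=O(n^2\log n+\log j)$ steps.

By Lemma~\ref{lem:cond}, there is an absolute constant $a$ with the following
property. If we perturb $v^{(0)}$, the coefficients of $\Phi$, and the current iterate
by at most $\eta\leq\Gamma^{-a}$, then the next iterate is still defined and moves by
at most $\Gamma^a\eta$. It therefore suffices to know $v^{(0)}$, $\hat u$ and the
coefficients of $\Phi$ within $2^{-L}$, where $L=j+O(r\log\Gamma)$. Up to sign, these
are $O(n^2)$ radicals of index $2^{O(n)}$. By Lemma~\ref{lem:root}, approximating them
takes $O(n^4+n^3\log j)$ operations. The $r$ steps take $O(rn^\omega)$ operations.

If $v$ is the last iterate, the radicals $\hat u_iv_i$ approximate $y^*_i$ with
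relative error $2^{-j}$. Replacing $\hat u$ by its approximation gives ordinary
numbers within additive error $2^{-j}$ of $y^*$.
\end{proof}

\section{Strongly polynomial time in the Turing model}\label{sec:turing}

The algorithm of Section~\ref{sec:real} raises numbers to exponentially large powers,
so their lengths need not stay polynomial. We now repair this.

\begin{thm}[{\bf Main Theorem of Section \ref{sec:turing}}]\label{thm:turing}
Given a PPS in SNF with $n$ variables and rational coefficients, we can compute $q^*$
within additive error $2^{-j}$ using $n^{O(1)}\log j$ operations, all on numbers of
length polynomial in $|P|$ and $j$.
\end{thm}

\begin{proof}
Let $t=O(n^5+n^3\log j)$ be an explicit bound on the number of operations in
Theorem~\ref{thm:real}. An {\em exponent search} for a number $\xi>0$ squares $2$
repeatedly until $2^{2^i}>\max\{\xi,1/\xi\}$, and then finds $\lfloor\log\xi\rfloor$ by
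binary search. It uses $O(i+1)$ operations, on numbers whose length is linear in that
of $\xi$. We say that it {\em fails}, and stop it, if $i$ exceeds $t$.

Below we describe an algorithm that makes $n^{O(1)}$ exponent searches and keeps all
lengths polynomial. If a search fails, then a number of length at least $2^t$ has
occurred, so $2^t$ is polynomially bounded in $|P|$ and $j$. In that case we restart
with the algorithm of Theorem~\ref{thm:real}. An operation at most doubles, up to an
additive constant, the greatest length of a numerator or denominator. So that
algorithm uses numbers of length $O(2^t(|P|+j))$, which is polynomial. We may
therefore assume that no search fails.

\smallskip
{\em Classification.} The entries of $T,M,H$ and the numbers $c_h,d_h$ are determined
by the input and the set $E$. They have polynomial length by Cramer's rule, and they
are maintained by (\ref{eq:update}).

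Let $u^\circ$ be the vector of Lemma~\ref{lem:balanced}. Replace each positive ratio
$a_{hk}=\bar M_{hk}/c_h$, $h\in R$, by $2^{\lfloor\log a_{hk}\rfloor}$, and let
$\tilde u$ be the resulting solution. By Lemma~\ref{lem:compare},
$u^\circ/2\leq\tilde u\leq u^\circ$. We compute $\log\tilde u$ exactly, by carrying out
the recurrences in the proof of Lemma~\ref{lem:balanced} on logarithms. This involves
only additions, comparisons, and divisions by $O(n)$-bit integers. The equations
$2\log\tilde u_h=\max_k(\lfloor\log a_{hk}\rfloor+\log\tilde u_k)$ show that
$\|\log\tilde u\|\leq\max_{h,k}|\lfloor\log a_{hk}\rfloor|$. So
$u_h:=2^{\lceil\log\tilde u_h\rceil}$ has polynomial length and is found with $O(t)$
operations. Since $u^\circ/2\leq u\leq2u^\circ$, the vector $u$ is balanced.

Lemmas \ref{lem:invariant}, \ref{lem:stop} and \ref{lem:cond} hold for every choice of
balanced vectors. With this choice, $u$, $\hat u$ and the coefficients of $\Phi$ are
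rationals of polynomial length.

\smallskip
{\em Moderate precision.} Let $\eta=\Gamma^{-a}$, for a sufficiently large constant
$a$. Start from $\min\{\one,Ku\}$, which is an $80n\kappa K$-estimate of $y^*$. Apply
$\mathcal N$ repeatedly. After each step, round every coordinate up to
$O(\log(1/\eta))$ significant bits, with relative error at most $\eta$, using an
exponent search and bisection. The iterates have polynomial length by
Proposition~\ref{prop:known}(c). By Lemma~\ref{lem:newton}, a step changes the
relative error from $\lambda$ to at most $\frac34\lambda+\eta$. So $O(\log\Gamma)$
steps give a $(1+5\eta)$-estimate $y$ of $y^*$.

\smallskip
{\em High precision.} Rounding to $j$ bits by bisection would cost $j$ comparisons.
Instead we use the inverse-free Newton iteration of Moser and Ulm (see \cite{Hald}),
with no rounding. Start from $v=\min\{v^{(0)},y/\hat u\}$ and $Y=\Phi'(v)^{-1}$, and
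repeat
\[ (v,Y)\ \mapsto\ (v_+,Y_+)=\big(v-Y\Phi(v),\ \ 2Y-Y\Phi'(v)Y\big). \]
Let $J=\Phi'(v^*)$ and $\delta=\|v-v^*\|+\|I-YJ\|$. We have
\begin{align*}
v_+-v^*&=(I-YJ)(v-v^*)-Y\big(\Phi(v)-J(v-v^*)\big),\\
I-Y_+J&=(I-YJ)^2+Y(\Phi'(v)-J)YJ.
\end{align*}
If $\delta\leq1$, then $\|Y\|\leq2\Gamma$, and Lemma~\ref{lem:cond} gives
$\delta_+\leq\Gamma^{O(1)}\delta^2$. Initially $\delta\leq\Gamma^{O(1)}\eta$. So
$O(\log j)$ repetitions bring $\hat uv$ within $2^{-j}$ of $y^*$.

The update is a polynomial map of degree at most $3$, with coefficients of polynomial
length. Write all entries over a common denominator. One repetition then at most
triples their length and adds a fixed polynomial in $|P|$. After $O(\log j)$
repetitions the length is still polynomial in $|P|$ and $j$.
\end{proof}

For a general PPS it remains to deal with large exponents. We replace a large fixed
number of offspring by a sum of geometric random variables with the same mean. The
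next lemma, proved in the Appendix, bounds the effect of this change.

\begin{lem}\label{lem:exponent}
Let $\alpha\geq\mu\geq2$ and $\theta=\frac{\mu-1}{\mu+1}$. Put $f(y)=1-(1-y)^\alpha$
and $g(y)=1-(1+\alpha y/\mu)^{-\mu}$. Then $g(y)\leq f(y)$ and
$g(\theta y)\geq\theta f(y)$ for all $y\in[0,1]$.
\end{lem}

\begin{cor}\label{cor:general}
The LFP of an arbitrary PPS can be approximated in strongly polynomial time. That is,
let $s$ be the total number of variables, nonzero coefficients and nonzero exponents.
Then additive error $2^{-j}$ is reached with $(sj)^{O(1)}$ operations, all on numbers
of length polynomial in $|P|$ and $j$. The same holds for the extinction probabilities
of a multi-type branching process and the termination probabilities of a stochastic
context-free grammar.
\end{cor}

\begin{proof}
With $O(s)$ auxiliary variables we make every equation affine, a product $x_i=x_kx_l$,
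or a power $x_i=x_k^\alpha$. Let $\mu=2^{j+2}$. Replace each power with $\alpha>\mu$ by
\[ x_i=x_{i'}^\mu,\qquad
x_{i'}=\frac{\mu}{\mu+\alpha}+\frac{\alpha}{\mu+\alpha}\,x_{i'}x_k, \]
where $x_{i'}$ is a new variable. For $x_k=1-y_k\in[0,1]$, the second equation forces
$x_{i'}=(1+\alpha y_k/\mu)^{-1}$. In terms of survival probabilities, we have thus
replaced $y_i=f(y_k)$ by $y_i=g(y_k)$.

Let $\tilde F$ be the resulting monotone map on the old variables, and let $\tilde y$
be its greatest fixed point in the cube. By Lemma~\ref{lem:exponent}, $\tilde F\leq F$
and $\tilde F(\theta y^*)\geq\theta y^*$. So $\theta y^*\leq\tilde y\leq y^*$, and
$\|\tilde y-y^*\|\leq2^{-j-1}$.

All exponents are now at most $\mu$. Repeated squaring gives a PPS in SNF with $O(sj)$
variables. Apply Theorem~\ref{thm:turing} to it, with error $2^{-j-1}$.
\end{proof}

\section{Upper bounds close to the cost of matrix multiplication}\label{sec:fast}

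In this section we count unit-cost operations and do not bound the lengths of numbers.
The algorithm is given $|P|$.

\begin{thm}[{\bf Main Theorem of Section \ref{sec:fast}}]\label{thm:fast}
Given a PPS in SNF with $n$ variables and rational coefficients, we can compute a
$(1+2^{-j})$-estimate of $\one-q^*$, and hence $q^*$ within additive error $2^{-j}$,
using $O(n^\omega(\log^5|P|+\log j))$ operations.
\end{thm}

We first show how to solve certain piecewise linear systems roughly. Then we use two
such systems to improve an estimate of $y^*$.

\subsection{Capped linear systems}

In this subsection $A,b,c$ are unrelated to the PPS. Fix $\beta\in(0,1)$. A
{\bf\em capped system} is an equation
\[ y=\min\{c,\ b+Ay\},\qquad\text{where }A\geq0,\quad c>\zero,\quad b\geq\beta c. \]
The spectral radius of $A$ may exceed $1$. By scaling the variables we can always
arrange $c=\one$. A vector $z\geq\zero$ is a {\em subsolution} if
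$z\leq\min\{c,b+Az\}$, and a {\em supersolution} if the reverse inequality holds.

Every subsolution $z$ lies below every supersolution $z'$. Indeed $z'>\zero$, and if
$r=\max_iz_i/z'_i>1$, then $z\leq\min\{c,b+rAz'\}<rz'$, a contradiction. Together with
Tarski's theorem, this shows that there is a unique nonnegative solution $\hat y$. We
use three further facts.
\begin{enumerate}
\item[(i)] {\em Deleting} variables, that is, setting them to $0$ and dropping their
equations, can only decrease the rest of the solution.
\item[(ii)] {\em Freezing} variables at an $r$-estimate of their values gives a capped
system whose solution is an $r$-estimate of the rest of $\hat y$.
\item[(iii)] Call $B$ a {\bf\em cut set} if the principal submatrix of $A$ outside $B$
has spectral radius less than $1$. Every set containing $\{i:\hat y_i=c_i\}$ is a cut
set.
\end{enumerate}
Facts (i) and (ii) follow by comparing subsolutions and supersolutions. For (iii),
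note that $A\hat y<\hat y$ outside such a set.

State elimination and capped substitution in a triangular factorization are familiar
from optimal stopping \cite{Sonin,BS}. The next lemma uses them in an order that loses
only a factor equal to the dimension.

\begin{lem}\label{lem:triangular}
Consider a capped system with $m$ variables, $c=\one$, and a given cut set $B$. With
$O(m^\omega)$ operations we can construct another one, with $m$ variables and
$c=\one$, whose matrix is strictly triangular outside $B$ and whose solution on $B$ is
an $m$-estimate of $\hat y_B$. If $B=\emptyset$, we can compute an $m$-estimate of
$\hat y$ within the same bound.
\end{lem}

\begin{proof}
Let $E$ be the complement of $B$, and let $p=(I-A_{EE})^{-1}\one$. Order $E$ so that
$p$ is nondecreasing. Since $I-A_{EE}$ is a nonsingular M-matrix, elimination in this
order gives
\[ I-A_{EE}=(D-L)(I-U). \]
Here $D$ is diagonal with entries in $(0,1]$, and $L,U\geq0$ are strictly lower and
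strictly upper triangular. The new system is
\begin{align*}
y_B&=\min\{\one,\ b_B+A_{BB}y_B+A_{BE}(I-U)^{-1}w\},\\
w&=\min\{\one,\ D^{-1}(b_E+A_{EB}y_B+Lw)\}.
\end{align*}
Let $(y_B,w)$ be its solution, and put $v_B=y_B$ and $v_E=(I-U)^{-1}w\geq w$. Then
\[ (I-A_{EE})v_E=(D-L)w\leq b_E+A_{EB}v_B, \]
with equality in row $i$ unless $w_i=1$. Hence $\min\{\one,b+Av\}\leq v\leq b+Av$.

Next, $(I-U)p=(D-L)^{-1}\one\geq\zero$, so $Up\leq p$. From $v_E=w+Uv_E$ we get
$v_i/p_i\leq1/p_i+\max_{k>i}v_k/p_k$ for $i\in E$, where an empty maximum is $0$. By
induction, $v_i/p_i\leq\sum_{k\geq i}1/p_k\leq m/p_i$. So $v\leq m\one$.

Thus $v$ is a supersolution and $v/m$ is a subsolution, and $v$ is an $m$-estimate of
$\hat y$. If $B=\emptyset$, then $w$ and $v$ are found by substitution.
\end{proof}

Fix $\theta\geq2$ and an integer $g\geq1$ with $\theta^{-g}\leq\beta$. We can shrink a
system to about the size of a cut set.

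\begin{lem}\label{lem:compress}
Given a capped system with $m$ variables and a cut set $B$, we can construct, with
$O(gm^\omega)$ operations, a capped system with $(g+1)|B|$ variables that include $B$.
In it, $B$ is again a cut set, and the solution on $B$ is a $2m^2\theta$-estimate of
$\hat y_B$. If $|B|=1$, this coordinate of the new solution can be computed with
$O(g)$ further operations.
\end{lem}

\begin{proof}
Let $E$ be the complement of $B$. By Lemma~\ref{lem:triangular}, at the cost of a
factor $m$, we may assume that $c=\one$ and that $E$ is ordered so that, within $E$,
$A_{lk}>0$ only if $l$ precedes $k$. Below, $y$ ranges over $\real^B_{\geq0}$.

Fix $i\in B$. For $Z\subseteq E$ and $k\in E$ define
\[ f^Z_k=A_{ik}+\sum_{l\in E\setminus Z}f^Z_lA_{lk},\qquad
s(Z)=\sum_{k\in Z}f^Z_k, \]
\[ \ell^Z(y)=b_i+A_{iB}y+\sum_{k\in E\setminus Z}f^Z_k(b_k+A_{kB}y). \]
The number $f^Z_k$ is the total weight of the paths from $i$ to $k$ with interior in
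$E\setminus Z$. It depends only on the part of $Z$ before $k$. Enlarging $Z$ can only
decrease $f^Z$ and the coefficients of $\ell^Z$. In the equations of $E$, choose the
cap on $Z$ and the affine term elsewhere, and substitute. This shows that
\begin{equation}\label{eq:stopping}
\hat y_i=\min\Big\{1,\ \min_{Z\subseteq E}\big(s(Z)+\ell^Z(\hat y_B)\big)\Big\}.
\end{equation}

We keep only $g+1$ of these sets. For $r=0,\ldots,g$, let $\tau_r=\theta^{-r}$. Build
$Z_r$ by scanning $E$ in order and including $k$ exactly when $f^{Z_r}_k\leq\tau_r$.
Then $s(Z_r)\leq m\tau_r$. Induction along $E$ shows:
\begin{equation}\label{eq:nested}
\text{if }f^Z_k\leq\tau_r\text{ for all }k\in Z,\text{ then }Z\subseteq Z_r.
\end{equation}
In particular $Z_{r+1}\subseteq Z_r$. So, writing $\ell_r=\ell^{Z_r}$, the affine
function $\ell_{r+1}-\ell_r$ has nonnegative coefficients.

For each $i\in B$, the new system has its own variables $t_0,\ldots,t_{g-1}$ and the
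equations
\[ y_i=\min\{1,\ \ell_0(y)+t_0\},\qquad
t_r=\min\{m\tau_r,\ \beta m\tau_r+(\ell_{r+1}-\ell_r)(y)+t_{r+1}\}, \]
where $t_g$ is the constant $m\tau_g$. This is a capped system, and its matrix is
nilpotent outside $B$. Substituting for the $t_r$ gives $y=G(y)$, where
\[ G_i(y)=\min\Big\{1,\ \min_{0\leq r\leq g}\Big(m\tau_r+\ell_r(y)
+\beta m\sum_{r'<r}\tau_{r'}\Big)\Big\}. \]
If $|B|=1$, the solution is the smallest fixed point of those affine pieces that have
slope less than $1$.

By (\ref{eq:stopping}), $G(\hat y_B)\geq\hat y_B$. It remains to show
$G(\mu\hat y_B)\leq\mu\hat y_B$ for $\mu=2m\theta$. In row $i$ this is clear if
$\hat y_i=1$. Otherwise $\hat y_i=s(Z)+\ell^Z(\hat y_B)$ for some $Z$ with $s(Z)<1$.
Take the largest $r\leq g$ with $\tau_r\geq s(Z)$. Then $\tau_r\leq\theta s(Z)+\beta$,
and $\ell_r\leq\ell^Z$ by (\ref{eq:nested}). Therefore
\[ G_i(\mu\hat y_B)\leq m\theta s(Z)+3m\beta+\ell^Z(\mu\hat y_B)
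\leq\mu\big(s(Z)+\ell^Z(\hat y_B)\big). \]
The last step uses $(\mu-1)\ell^Z(\zero)\geq(\mu-1)\beta\geq3m\beta$.

Finally we count operations. For a fixed $r$, we compute the numbers $f^{Z_r}_k$ for
all $i\in B$ together. Process the first half of $E$ recursively, pass its
contribution to the second half by one matrix product, and process the second half
recursively. For a block of $e$ variables the product costs $O(me^{\omega-1})$. So the
total, including one more product to form the $\ell_r$, is $O(m^\omega)$.
\end{proof}

\begin{lem}\label{lem:capped}
For any capped system with $n$ variables, we can compute a $\Lambda$-estimate of its
solution with $O(g^{\omega+1}n^\omega)$ operations, where
$\Lambda=\big(2\theta\,n^4(g+1)^4\big)^{\lceil\log n\rceil+1}$.
\end{lem}

\begin{proof}
We recurse on the size $k$ of a known cut set $B$, starting with the set of all
variables. Every system that occurs has at most $m=n(g+1)$ variables. We claim the
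factor $\Lambda_k=(2\theta m^4)^{\lceil\log k\rceil+1}$.

First shrink the system by Lemma~\ref{lem:compress}, and call the result $\Sigma$. If
$k=1$, compute the solution of $\Sigma$ on $B$ exactly. Otherwise split $B$ into halves
$B_1$ and $B_2$, and do the following.
\begin{enumerate}
\item Delete $B_2$ from $\Sigma$, so that $B_1$ is a cut set, and recurse. Let $W_1$
be the set of variables whose estimate is at least their cap.
\item Delete $W_1$ from $\Sigma$, keeping $B_2$. By (iii), applied to the system in
step 1, $B_2$ is a cut set of the result. Recurse, and define $W_2$ in the same way.
\item Freeze $W=W_1\cup W_2$ in $\Sigma$ at its caps. By (iii), applied to the system
in step 2, the empty set is a cut set of the result. Apply Lemma~\ref{lem:triangular}.
\end{enumerate}
By (i), the caps on $W$ form a $\Lambda_{\lceil k/2\rceil}$-estimate of the solution of
$\Sigma$ on $W$. The errors of the two calls do not multiply, because neither call
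uses numerical values from the other. By (ii), step 3 gives an
$m\Lambda_{\lceil k/2\rceil}$-estimate of the solution of $\Sigma$.

In both cases, now freeze $B$ in the original system at the values found, and apply
Lemma~\ref{lem:triangular}. Shrinking loses a factor $2m^2\theta$, and this last step
loses a factor $m$. This proves the claimed factor $\Lambda_k$.

Each call receives a system with $O(gk)$ variables, and spends $O(g^{\omega+1}k^\omega)$
operations outside its two recursive calls. Summing over the recursion gives the
bound.
\end{proof}

\subsection{Improving an estimate}

We return to the PPS and to the notation of Section 2.

\begin{lem}\label{lem:round}
Let $u\leq\one$ be a $K$-estimate of $y^*$, where $K>1$ and $\sqrt K$ is given. Let
$\beta=K^{-3}$. Suppose that we can compute $\Lambda$-estimates for capped systems
with $n$ variables. Then two such computations and $O(n^\omega)$ further operations
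give a $32\Lambda^2\sqrt K$-estimate $u'\leq\one$ of $y^*$.
\end{lem}

\begin{proof}
We have $F(y)=b+F'(u)y+2Q(u,y)-Q(y,y)$. Put $a=X(u)b/u$ and
$\tQ(v,w)=X(u)Q(uv,uw)/u$. Then $z=y^*/u\in[1/K,1]^n$ is a fixed point of
\[ \Psi(v)=a+2\tQ(\one,v)-\tQ(v,v). \]
Each $\tQ_i(v,w)$ is a nonnegative combination of forms $(v_kw_l+v_lw_k)/2$, so $\Psi$
is monotone on the cube. Consequently
\begin{equation}\label{eq:slack}
a+\tQ(z,z)\geq K^{-2}\Psi(\one)\geq K^{-2}z\geq\beta\one.
\end{equation}

The first capped system is
\[ p=\min\{\one,\ \beta\one+a+2\tQ(\one,p)\}. \]
It has $z$ as a subsolution, so its solution $p$ is at least $z$. Compute a
$\Lambda$-estimate $\bar p\leq\one$ of $p$. With $\gamma=1/\sqrt K$, the second capped
system is
\[ v=\min\{\bar p,\ \mathcal L(v)\},\qquad
\mathcal L(v)=\beta\one+a+2\tQ(\one,v)-\frac\gamma\Lambda\,\tQ(\bar p,\ v-\gamma\bar p). \]
The affine map $\mathcal L$ has nonnegative coefficients, and its constant term is at
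least $\beta\one$. Both systems can be formed with $O(n^\omega)$ operations.

We claim that the solution $v$ of the second system satisfies $z\leq v\leq\lambda z$,
where $\lambda=32\Lambda\sqrt K$. The lemma then follows: compute a $\Lambda$-estimate
$\bar v\leq\one$ of $v$, and put $u'=u\bar v$.

\smallskip
{\em Lower bound.} Let $w=\max\{z,\gamma p\}\leq\bar p$. Since $p\leq\bar p$, we have
\[ \mathcal L(w)\geq\mathcal L(\gamma p)\geq\beta\one+a+2\gamma\tQ(\one,p)\geq\gamma p. \]
Since $(\gamma/\Lambda)\bar p\leq\gamma p\leq w$, we also have
$\mathcal L(w)\geq\Psi(w)\geq\Psi(z)=z$. So $w$ is a subsolution, and $z\leq w\leq v$.

\smallskip
{\em Upper bound.} Now let $w=\min\{\bar p,\lambda z\}$. We have
$\lambda z\geq2\gamma\one$, and hence $w\geq\gamma\bar p$. The contribution of a form
with indices $k,l$ to $\mathcal L(w)$ is a nonnegative multiple of
\[ \phi(w)=w_k+w_l-\frac{\gamma}{2\Lambda}
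\big[\bar p_k(w_l-\gamma\bar p_l)+\bar p_l(w_k-\gamma\bar p_k)\big]. \]
We show that
\begin{equation}\label{eq:form}
\phi(w)\leq\lambda(z_k+z_l-z_kz_l)-z_kz_l.
\end{equation}
Suppose first that $\lambda z_k\geq4\bar p_k$ and $\lambda z_l\geq4\bar p_l$. Then
$\phi(w)\leq\bar p_k+\bar p_l\leq\frac\lambda2\max\{z_k,z_l\}$, while the right side of
(\ref{eq:form}) is at least $(\lambda-1)\max\{z_k,z_l\}$. Otherwise we may assume
$\bar p_k>\lambda z_k/4$. Since $\phi$ is monotone,
\[ \phi(w)\leq\phi(\lambda z)\leq\lambda(z_k+z_l)
-\frac\gamma{2\Lambda}\cdot\frac{\lambda z_k}4\cdot\frac{\lambda z_l}2
=\lambda(z_k+z_l)-2\lambda z_kz_l. \]
So (\ref{eq:form}) holds in both cases. Summing over the forms and using
(\ref{eq:slack}), we get
\[ \mathcal L(w)\leq\beta\one+a+\lambda(z-a)-\tQ(z,z)\leq\lambda z. \]
Thus $w$ is a supersolution, and $v\leq w\leq\lambda z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fast}]
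By Proposition~\ref{prop:known}(c), $\one$ is a $2^{4|P|}$-estimate of $y^*$. Let
$h=\lceil\log n\rceil+1$. Suppose that we have a $K$-estimate, where $K=4^k$ and
$k\geq8h$ is an integer. Take $\theta=2^{\lfloor k/(8h)\rfloor}$ and $g=96h$, so that
$\theta^{-g}\leq K^{-3}$. These parameters can be computed with $O(\log|P|)$
operations.

Lemma~\ref{lem:capped} gives $\Lambda\leq K^{1/16}2^{O(\log^2n)}$, at a cost of
$O(n^\omega\log^4n)$ operations. Lemma~\ref{lem:round} then gives an estimate with
factor $K^{5/8}2^{O(\log^2n)}$. Rounded up to a power of $4$, this factor is at most
$K^{3/4}$ unless $\log K=O(\log^2n)$. So after $O(\log|P|)$ rounds we have a
$2^{O(\log^2n)}$-estimate. By Lemma~\ref{lem:newton}, $O(\log^2n+\log j)$ Newton steps
finish the computation. Since $n\leq|P|$, the bound follows.
\end{proof}

\section{Limits of the results}

For $\delta,d\in(0,1)$, consider the PPS
\begin{equation}\label{eq:example}
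x_1=\frac{x_2+1-\delta}2,\qquad x_2=x_1^2,\qquad
x_3=\frac{x_4+d}{1+d},\qquad x_4=x_1x_3.
\end{equation}
Its LFP has $q^*_1=1-\sqrt\delta$ and $q^*_3=d/(d+\sqrt\delta)$.

\begin{prop}\label{prop:limits}
\mbox{}
\begin{enumerate}
\item[(a)] Newton's method, started at $\zero$, can need $\Omega(|P|)$ iterations to
reach error $1/4$ on (\ref{eq:example}).
\item[(b)] On a fixed PPS, every algorithm can be forced to use $\Omega(\log j)$
operations for error $2^{-j}$.
\item[(c)] With a number of operations independent of the coefficients, one cannot
output an ordinary number that is a $2$-estimate of $1-q^*_1$. Nor can one approximate,
within additive error $1$, the finite LFP of a general system with nonnegative
coefficients.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Take $d=\sqrt\delta=2^{-L}$, so that $|P|=\Theta(L)$. A Newton step sends
$y_1=1-x_1$ to $(y_1+\delta/y_1)/2$. So $y_1\geq2^{-r}$ after $r$ steps. The iterates
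satisfy $x\leq P(x)$ \cite{EY,EKL}, and hence $x_3\leq d/(d+y_1)$. For $r\leq L-2$ this
is at most $1/5$, whereas $q^*_3=1/2$.

(b) Take $\delta=d=1/2$. A rational within $2^{-j}$ of the quadratic irrational $q^*_1$
has length $\Omega(j)$. The inputs have length $O(\log j)$, and an operation increases
the greatest length by at most a constant factor.

(c) Fix $d=1/2$. An algorithm with a bounded number of operations follows the same
branch for all sufficiently small $\delta$. Its output is then a fixed rational
function of $\delta$, which cannot have order $\delta^{1/2}$ or $\delta^{-1/2}$. This
proves the first claim. For the second, replace the third equation by $x_3=x_4+1$, so
that $q^*_3=\delta^{-1/2}$.
\end{proof}

Thus the dependence on $j$ in Theorems \ref{thm:real}, \ref{thm:turing} and
\ref{thm:fast} is optimal for fixed $n$. The radicals in the second part of
Theorem~\ref{thm:real} cannot be replaced by ordinary numbers, and the assumption that
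the system is probabilistic cannot be dropped.

The exponent $\omega$ in Theorem~\ref{thm:fast} is tied to exact linear algebra, even
for constant error. Consider an absorbing Markov chain with rational probabilities,
start state $1$, and two absorbing states. Let $\pi$ be the probability of ending in
the first of them. Use the usual linear equations for the transient states, and give
the absorbing states the right-hand sides $x_1^2$ and $1$. Then
$x_1=\pi x_1^2+1-\pi$, so $q^*_1<1$ exactly when $\pi>1/2$. Append the last two
equations of (\ref{eq:example}), on fresh variables, with $d$ exponentially small in
the size of the chain. Their value $d/(d+1-q^*_1)$ is $1$ if $\pi\leq1/2$, and at most
$1/4$ otherwise. So a smaller exponent in Theorem~\ref{thm:fast}, even for error
$1/4$, would give the same exponent for comparing a hitting probability exactly with
$1/2$.

This is a reduction and not an unconditional lower bound. We also do not obtain both
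of our bounds at once: it remains open whether $n^{\omega+o(1)}\log j$ operations
suffice with no dependence on the coefficients.

\appendix

\section{Proofs deferred from Sections 2--4}

\subsection{Proof of Lemma \ref{lem:newton}}

We may assume $\lambda>0$. Let $\Delta=y-y^*$, so that $\zero\leq\Delta\leq\lambda y^*$.
Expanding $F$ at $y$ gives $y^*=F(y)-F'(y)\Delta-Q(\Delta,\Delta)$. Hence
\[ y+X(y)(F(y)-y)-y^*=X(y)Q(\Delta,\Delta)\geq\zero. \]
By (\ref{eq:cone}), $(I-F'(y))y^*\geq(\lambda^{-2}+2\lambda^{-1})Q(\Delta,\Delta)$.
Multiplying by $X(y)$ gives $X(y)Q(\Delta,\Delta)\leq\lambda'y^*$, where
$\lambda'=\lambda^2/(1+2\lambda)$. Taking the minimum with $\one\geq y^*$ preserves
both bounds.

Note that $1+1/\lambda'=(1+1/\lambda)^2$. Start with $\lambda=K$, and let $\lambda_r$
be the bound after $r$ steps. If $2^r\geq K(j+1)$, then
$1+1/\lambda_r\geq(1+1/K)^{K(j+1)}\geq2^{j+1}$, so $\lambda_r\leq2^{-j}$. \qed

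\subsection{Proof of Lemma \ref{lem:balanced}}

For $h\in R$, put $a_{hk}=\bar M_{hk}/c_h$. For $h\in C$, put $a_{hh}=1$ and $a_{hk}=0$
for $k\neq h$. We need a positive solution of
\[ u_h^2=\max_{k\in S}a_{hk}u_k\qquad(h\in S). \]
Every row has a positive entry. In logarithmic coordinates this is therefore a fixed
point equation for a contraction with factor $1/2$, and it has a unique solution.

Let $W_0$ be the identity matrix, and define
$W_{\ell+1}(h,k)=\max_iW_\ell(h,i)^2a_{ik}$. By induction,
$u_h^{2^\ell}=\max_kW_\ell(h,k)u_k$. It follows that
\[ u_k\ \geq\ \gamma_k:=\max_{1\leq\ell\leq n+1}W_\ell(k,k)^{1/(2^\ell-1)}. \]
Choose for each $h$ a successor $k$ that attains the maximum in its equation. If $k$
lies on a cycle of successors, then substitution around that cycle gives
$u_k\leq\gamma_k$, so $u_k=\gamma_k$. Since $|S|\leq n+1$, following $n$ successors
from any $h$ leads onto such a cycle. Therefore
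\[ u_h=\Big(\max_kW_n(h,k)\gamma_k\Big)^{1/2^n}. \]
This is a radical of index $2^n(2^\ell-1)\leq4^{n+1}$. The matrices $W_\ell$ cost
$O(n^4)$ operations, and the maxima cost $O(n^2)$ comparisons of radicals. \qed

\subsection{Proof of Lemma \ref{lem:root}}

Let the radical be $\xi=w^{1/\nu}$. Comparing a number with $\xi$ costs $O(\log\nu)$
operations. If $\xi\leq2^{-L}$, output $0$. Otherwise find $\lfloor\log\xi\rfloor$ with
$O(\log L)$ comparisons, using a table of the numbers $2^{2^i}$. Then $O(\log\nu)$
bisection steps give a $(1+\frac1{2\nu})$-estimate of $\xi$.

By Taylor's formula, a Newton step for $x^\nu=w$, taken from above, stays above $\xi$
and changes the relative error from $\epsilon$ to at most $\nu\epsilon^2/2$. So
$O(\log L)$ steps, of $O(\log\nu)$ operations each, give relative error $2^{-2L}$. \qed

\subsection{Proof of Lemma \ref{lem:exponent}}

Regard $g$ as a function on $[0,\infty)$. Both $f$ and $g$ are increasing, with
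inverses
\[ f^{-1}(t)=\frac1\alpha\int_0^t(1-\tau)^{-1+1/\alpha}\,d\tau,\qquad
g^{-1}(t)=\frac1\alpha\int_0^t(1-\tau)^{-1-1/\mu}\,d\tau. \]
Thus $g^{-1}\geq f^{-1}$ on $[0,1)$, and so $g\leq f$. Next, Bernoulli's inequality
gives $1-\theta\tau\geq(1-\tau)^\theta$, and we have
$\theta(1+1/\mu)=1-1/\mu\leq1-1/\alpha$. Hence, for $t\in[0,1]$,
\[ g^{-1}(\theta t)=\frac\theta\alpha\int_0^t(1-\theta\tau)^{-1-1/\mu}\,d\tau
\leq\theta f^{-1}(t). \]
Taking $t=f(y)$ gives $\theta f(y)\leq g(\theta y)$. \qed

\end{document}
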